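\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\tK}{\widetilde K}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Bi-H\"older extensions on domains of finite type]{Bi-H\"older extensions and the Gromov boundary of pseudoconvex domains of finite type in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smoothly bounded domain in $\C^n$ is pseudoconvex of finite D'Angelo type if and only if the identity extends to a bi-H\"older map from its Euclidean closure onto its Gromov closure for the Kobayashi distance. The dimension is arbitrary, and Gromov hyperbolicity is not assumed. It follows that Kobayashi quasi-isometries between such domains induce bi-H\"older homeomorphisms of the boundaries. The main tool is a bound, along holomorphic discs, for the polarized Taylor polynomials of a defining function.
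\end{abstract}
\maketitle

\section{Introduction}

A bounded domain $\Omega\subset\C^n$ has a Euclidean boundary, and its Kobayashi distance $d_K$ gives it a Gromov boundary. A quantitative comparison of the two leads to extension theorems for quasi-isometries. Balogh and Bonk \cite{BB} made this comparison for strictly pseudoconvex domains. For smoothly bounded convex domains of finite type the two boundaries were identified by Zimmer \cite{Z1}, and the identification is bi-H\"older \cite{Z2,LWZ}. Fiacchi \cite{F} identified them for pseudoconvex domains of finite type in $\C^2$. Liu, Pu and Wang \cite[Theorems 1.1 and 1.2]{LPW} then showed that this identification is bi-H\"older as well, and deduced that quasi-isometries between such domains have bi-H\"older boundary maps. Their distance estimates were refined in \cite{LiPW}.

In higher dimensions the known results need further hypotheses. Gromov hyperbolicity holds for finite type domains of Levi corank one \cite{Zh}. Sarkar obtained the bi-H\"older identification for $\C$-convex domains of finite type \cite[Corollary 6.14]{S1}. He also obtained bi-H\"older extensions of bi-Lipschitz bijections between finite type domains that are holomorphic homogeneous regular \cite[Theorem 1.3]{S2}.

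The general case presents two difficulties. First, Edigarian \cite{E2} found a domain of finite type in $\C^3$ that is not Gromov hyperbolic. Second, one needs the estimate $d_K(o,x)\ge \alpha\log(1/\delta(x))-C$, where $o$ is a base point and $\delta$ is the Euclidean distance to $\partial\Omega$. A bound of this kind was left open for $n\ge3$ in \cite{LPW}. Edigarian's recent proof of completeness \cite{E1} gives a lower bound of order $(\log\log(1/\delta))^2$. Bounded holomorphic functions cannot give the estimate, since a domain of finite type can be Carath\'eodory incomplete \cite{Peak}.

In this paper we extend the theorem of Liu, Pu and Wang to all dimensions and to the closure of the domain. In this form it also has a converse. The Gromov closure $\overline\Omega^G=\Omega\cup\partial_G\Omega$ and the visual distances $\rho_\varepsilon$ are given by the usual constructions with Gromov sequences and chains, which make sense without hyperbolicity (Section \ref{gromov}). Our main result is the following.

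\begin{thm}\label{main}
For a bounded domain $\Omega\subset\C^n$ with smooth boundary, endowed with the Kobayashi distance, the following are equivalent.
\begin{enumerate}
\item[(i)] $\Omega$ is pseudoconvex and of finite D'Angelo type.
\item[(ii)] For some $\varepsilon\in(0,1]$, the identity of $\Omega$ extends to a bi-H\"older bijection
\[
id:(\overline\Omega,|\cdot|)\longrightarrow(\overline\Omega^G,\rho_\varepsilon).
\]
\end{enumerate}
In this case \textup{(ii)} holds for all small $\varepsilon$. In particular, $id:\partial\Omega\to\partial_G\Omega$ is a bi-H\"older homeomorphism.
\end{thm}

Behind it is an estimate for the Gromov product $(x|y)_o$ of $d_K$. Put
\[
t(x,y)=|x-y|+\delta(x)\vee\delta(y).
\]

\begin{thm}\label{product}
Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain of finite type. There are $\kappa,C>0$ and $N\in\mathbb N$ such that, for all $x,y\in\Omega$,
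\begin{enumerate}
\item[(a)] $t(x,y)\le Ce^{-\kappa(x|y)_o}$;
\item[(b)] there are points $x=x_0,x_1,\dots,x_N=y$ with $e^{-(x_{i-1}|x_i)_o}\le C\,t(x,y)^\kappa$ for all $i$.
\end{enumerate}
If $(\Omega,d_K)$ is Gromov hyperbolic, one can take $N=1$, and $id:\partial\Omega\to\partial_G\Omega$ is bi-H\"older for every visual metric.
\end{thm}

For $n=2$ the last assertion, together with \cite{F}, is \cite[Theorem 1.1]{LPW}. The next result removes the restriction on the dimension from \cite[Theorem 1.2]{LPW}. It also removes the homogeneous regularity hypothesis from the Kobayashi case of \cite[Theorem 1.3]{S2}.

\begin{thm}\label{qi}
Let $\Omega_1,\Omega_2$ be smoothly bounded pseudoconvex domains of finite type. There is $\kappa>0$, depending only on the domains, such that every $(\lambda,k)$-quasi-isometry $f:\Omega_1\to\Omega_2$ of the Kobayashi distances has an extension $\bar f:\overline\Omega_1\to\overline\Omega_2$ with the following properties. It is continuous at each boundary point, and it restricts to a $(\kappa/\lambda)$-bi-H\"older homeomorphism $\partial\Omega_1\to\partial\Omega_2$. If $k=0$ and $f$ is onto, then $\bar f$ is bi-H\"older on $\overline\Omega_1$.
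\end{thm}

The proofs rest on estimates for the Kobayashi metric $K$. On a smoothly bounded pseudoconvex domain of finite type there are $m\ge1$ and $c>0$ with
\begin{equation}\label{power}
K(z,X)\ge c\,\frac{|X|}{\delta(z)^{1/m}},\qquad z\in\Omega,\ X\in\C^n.
\end{equation}
See Cho \cite{Cho}, and \cite[Section 3]{E1} for an independent proof. Let $r$ be a smooth defining function equal to the signed distance near $\partial\Omega$. In place of the Catlin-type metric of \cite{LPW}, which is specific to $\C^2$, we use
\[
\tK(z,X)=K(z,X)\vee\frac{2|\partial r(z)X|}{|r(z)|}.
\]
As in \cite{LPW}, let
\[
g_m(x,y)=2\log\frac{|x-y|^m+\delta(x)\vee\delta(y)}{\sqrt{\delta(x)\delta(y)}}.
\]

\begin{thm}\label{est}
Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain of finite type, and let $m$ satisfy \eqref{power}. There are $\alpha\in(0,1]$ and $C>0$ such that $\alpha\tK\le K\le\tK$ and, for all $x,y\in\Omega$,
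\begin{gather}
d_K(x,y)\ge\alpha\left|\log\frac{\delta(x)}{\delta(y)}\right|-C,\label{log}\\
g_m(x,y)-C\le d_{\tK}(x,y)\le g_1(x,y)+C.\label{gm}
\end{gather}
The Gromov boundary of $d_{\tK}$ is $\partial\Omega$, and its Gromov product satisfies
\begin{equation}\label{tprod}
C^{-1}|a-b|^m\le\exp\bigl(-(a|b)^{\tK}_o\bigr)\le C|a-b|,\qquad a,b\in\partial\Omega.
\end{equation}
The left inequality in \eqref{tprod} holds for exactly those $m\ge1$ for which \eqref{power} holds.
\end{thm}

\begin{rmk}
Thus no chains are needed for the bi-Lipschitz equivalent distance $d_{\tK}$. For $d_K$ itself, on a domain that is not Gromov hyperbolic, we do not know whether one can always take $N=1$ in Theorem \ref{product}.
\end{rmk}

Section 2 collects definitions and auxiliary facts. Section 3 contains the polarization bound (Theorem \ref{polar}) and the proof of Theorem \ref{est}. Theorems \ref{main}--\ref{qi} are proved in Section 4.

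\section{Preliminaries}

\subsection{Notation}
(1) We write $a\vee b=\max\{a,b\}$ and $a\wedge b=\min\{a,b\}$. The relation $f\lesssim g$ means $f\le Cg$, and $f\asymp g$ means $f\lesssim g\lesssim f$. The positive constants $C,c$ may change from line to line.

(2) $D(\zeta,R)$ is the open disc in $\C$ with center $\zeta$ and radius $R$. We put $D_R=D(0,R)$ and $\D=D_1$.

(3) Smooth means $C^\infty$. For $z$ near $\partial\Omega$, the nearest boundary point is $\pi(z)$. The outer unit normal is $\vec n$.

(4) A point $\xi\in\partial\Omega$ has finite type if $\operatorname{ord}(r\circ\psi)/\operatorname{ord}(\psi-\xi)$ is bounded over all nonconstant holomorphic germs $\psi:(\C,0)\to(\C^n,\xi)$; see \cite{DA}.

\subsection{The Kobayashi metric}
Recall that $K(z,X)$ is the infimum of the numbers $a>0$ for which some holomorphic $\phi:\D\to\Omega$ has $\phi(0)=z$ and $a\phi'(0)=X$. The distances $d_K$ and $d_{\tK}$ are the infima of the corresponding lengths of piecewise $C^1$ curves. On a smoothly bounded domain,
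\[
|X|\lesssim K(z,X)\le\frac{|X|}{\delta(z)},\qquad \tK(z,X)\lesssim\frac{|X|}{\delta(z)},
\]
and $\tK(z,\vec n(\pi(z)))=1/\delta(z)$ near $\partial\Omega$. Integrating along the segment from $x$ to $y$ when $|x-y|^{1/2}\le\delta(x)\wedge\frac12$, we see that every pair $x,y\in\Omega$ satisfies
\begin{equation}\label{alt}
d_K(x,y)\le2|x-y|^{1/2}\quad\text{or}\quad t(x,y)\lesssim|x-y|^{1/2}.
\end{equation}

Suppose that $t=t(x,y)$ is small. The \emph{standard path} from $x$ to $y$ follows the inner normal through $x$ to depth $12t$, crosses by a segment to the point of depth $12t$ on the normal through $y$, and follows that normal to $y$.

\begin{lemma}\label{path}
Let $\Omega$ be smoothly bounded. The standard path lies in $\{\delta\le18t\}$ and has $\tK$-length at most $g_1(x,y)+C$. Moreover, $d_K\le d_{\tK}\le g_1+C$ on $\Omega\times\Omega$.
\end{lemma}

\begin{proof}
Since $|\pi(x)-\pi(y)|\le3t$ and $\vec n$ is Lipschitz, the middle segment has Euclidean length at most $6t$. Hence $6t\le\delta\le18t$ on it, and its $\tK$-length is bounded. The two normal segments have lengths $\log(12t/\delta(x))$ and $\log(12t/\delta(y))$. If $t$ is not small, move $x$ and $y$ along normals into a fixed compact set and join them there.
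\end{proof}

The next lemma is the first step of Edigarian's argument in \cite[Section 2]{E1}.

\begin{lemma}\label{small}
Let $\Omega$ be smoothly bounded, pseudoconvex and of finite type. There is $\beta\in(0,1]$ such that $|\phi(\zeta)-\phi(0)|\lesssim\delta(\phi(0))^\beta$ for all holomorphic $\phi:\D\to\Omega$ and $|\zeta|\le1/2$.
\end{lemma}

\begin{proof}
By Diederich and Forn\ae ss \cite{DF}, for every small $\beta>0$ there is a plurisubharmonic function $u$ on $\Omega$ with $-u\asymp\delta^\beta$. Take $\beta\le1/m$. By \eqref{power}, $|\phi'|\lesssim-u\circ\phi$ on $D_{3/4}$. The right side is superharmonic, so $\int_{D_{3/4}}|\phi'|\lesssim\delta(\phi(0))^\beta$. Since $|\phi'|$ is subharmonic, $|\phi'|\lesssim\delta(\phi(0))^\beta$ on $D_{1/2}$.
\end{proof}

\subsection{Semialgebraic sets}
A semialgebraic set has \emph{complexity} at most $B$ if it lies in a real vector space of dimension at most $B$ and is a Boolean combination of at most $B$ polynomial inequalities of degree at most $B$. The coefficients are unrestricted. We use two standard facts \cite[Chapters 2 and 6]{vdD}. A set defined by a fixed first-order formula has complexity bounded independently of the parameters in the formula. A coordinate projection of a set of bounded complexity has a section whose graph has bounded complexity.

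The following lemma says that such a section is almost monomial on a long annulus. Compare the monomialization lemma of Binyamini and Novikov \cite{BN}.

\begin{lemma}\label{annulus}
For every $B$ there are $c\in(0,1)$, $q\in\mathbb N$ and $L_0$ with the following property. Let $S\subset\R\times\C^p$ have complexity at most $B$, and suppose that its projection to $\R$ contains $[1,e^L]$, where $L\ge L_0$. Then there are $\tau_*>0$ and a holomorphic map $f=(f_1,\dots,f_p)$ on the strip $|\re\omega|\le cL$, with period $2\pi iq$, such that $(\tau_*e^\omega,f(\omega))\in S$ for real $\omega$ and
\begin{equation}\label{mono}
f_l(\omega)=f_l(0)\,e^{\nu_l\omega}\bigl(1+O(e^{-cL})\bigr),\qquad \nu_l\in\tfrac1q\mathbb Z,\quad \nu_l=O(1).
\end{equation}
The implied constants depend only on $B$.
\end{lemma}

\begin{proof}
Take a section of bounded complexity over $[1,e^L]$. After removing a bounded number of points, on each remaining interval each component $w$ of the section is real analytic and satisfies an irreducible polynomial equation $\Phi(\tau,w)=0$ of bounded degree. Constant components satisfy \eqref{mono} with exponent $0$. For the others, remove also the moduli of the zeros of the leading coefficient, the constant coefficient and the discriminant of $\Phi(\tau,\cdot)$.

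Some remaining interval has logarithmic length $6\ell$ with $\ell\gtrsim L$. Let $\tau_*$ be its logarithmic midpoint. As functions of $\omega=\log(\tau/\tau_*)$, the nonconstant components extend to zero-free holomorphic functions $f_l$ on $|\re\omega|<3\ell$. They have period $2\pi iq$, where $q$ depends only on $B$.

On a disc of radius $1$, the function $f_l$ takes each value a bounded number of times. Bloch's theorem applied to $\log f_l$ therefore gives $|f_l'/f_l|\le C$ on $|\re\omega|\le2\ell$. Expand $f_l'/f_l$ in powers of $e^{\omega/q}$. The constant term $\nu_l$ is bounded, and it lies in $\frac1q\mathbb Z$ because $f_l$ is periodic. By Cauchy's estimates and termwise integration, $\log f_l-\nu_l\omega$ is constant up to $O(e^{-\ell/q})$ on $|\re\omega|\le\ell$.
\end{proof}

\subsection{The Gromov boundary}\label{gromov}
Let $(X,d)$ be a metric space with base point $o$, and let
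\[
(x|y)_o=\tfrac12\bigl(d(o,x)+d(o,y)-d(x,y)\bigr).
\]
Then $d(o,x)-d(x,y)\le(x|y)_o\le d(o,x)$.

\begin{defn}
(1) A sequence $(x_i)$ is a \emph{Gromov sequence} if $(x_i|x_j)_o\to\infty$ as $i,j\to\infty$. Two Gromov sequences are \emph{related} if $(x_i|y_i)_o\to\infty$.

(2) The \emph{Gromov boundary} $\partial_GX$ is the set of Gromov sequences modulo the equivalence relation generated by this relation. We put $\overline X^G=X\cup\partial_GX$. For $a,b\in\partial_GX$, the product $(a|b)_o$ is the infimum of $\liminf(x_i|y_i)_o$ over representatives of $a$ and $b$.

(3) For $0<\varepsilon\le1$, the \emph{visual distance} is
\[
\rho_\varepsilon(x,y)=\inf\sum_i\Bigl(d(x_{i-1},x_i)\wedge e^{-\varepsilon(x_{i-1}|x_i)_o}\Bigr),
\]
where the infimum is over finite chains from $x$ to $y$. Gromov sequences are $\rho_\varepsilon$-Cauchy and related ones are asymptotic, so $\rho_\varepsilon$ extends to a pseudometric on $\overline X^G$.
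\end{defn}

The space is \emph{Gromov hyperbolic} if $(x|y)_o\ge(x|z)_o\wedge(z|y)_o-C$ for all $x,y,z$. The relation in (1) is then already transitive. A \emph{visual metric} is a metric on $\partial_GX$ comparable to $e^{-\varepsilon(a|b)_o}$ for some $\varepsilon>0$. Formula (3) is the standard construction of such metrics \cite[III.H.3]{BH}, truncated by $d$ so that it vanishes on the diagonal of $X$; compare \cite{DSU}. For the boundary of a general metric space see \cite{WW}.

\begin{lemma}\label{subseq}
In a proper geodesic space, every sequence with $d(o,x_i)\to\infty$ has a Gromov subsequence.
\end{lemma}

\begin{proof}
Along a subsequence, geodesics $\gamma_i$ from $o$ to $x_i$ converge locally uniformly. For each $s$ we then have $(x_i|x_j)_o\ge(\gamma_i(s)|\gamma_j(s))_o\to s$.
\end{proof}

A map $f:X\to Y$ is a \emph{$(\lambda,k)$-quasi-isometry} if
\[
\lambda^{-1}d(x,y)-k\le d(f(x),f(y))\le\lambda d(x,y)+k
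\]
and $Y$ lies in a bounded neighborhood of $f(X)$. A bijection is \emph{$\theta$-bi-H\"older} if $d(x,y)^{1/\theta}\lesssim d(f(x),f(y))\lesssim d(x,y)^\theta$.

\section{Estimates of the Kobayashi metric}

In this section $\Omega$ is smoothly bounded and pseudoconvex. Fix an integer $d\ge2$ and put $\vartheta=1/(4d)$. Let $M$ be the dimension of the space $\mathcal P$ of holomorphic polynomials of degree at most $d$ on $\C^n$.

Given $\xi\in\partial\Omega$, we translate $\xi$ to the origin and denote by $P$ the Taylor polynomial of $r$ of degree $d$ there. Its \emph{polarization} $P(z,w)$ is holomorphic in $z$, antiholomorphic in $w$, and satisfies $P(z,z)=P(z)$. All constants are independent of $\xi$.

\begin{thm}\label{polar}
There are $h_0,\tau_0>0$ such that the following holds for $0<h\le h_0$. If $\phi:\D\to\Omega$ is holomorphic, $\delta(\phi(0))\le h$ and $|\phi|\le h^{2/d}$, then
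\[
|P(\phi(\zeta),\phi(\eta))|\le8h\qquad\text{for }\zeta,\eta\in D_{\tau_0}.
\]
\end{thm}

Taylor polynomials and their decompositions into squares are also used in \cite{DA,E1}. Our argument exploits the fact that the kernel $P(\phi(\zeta),\phi(\eta))$ has rank at most $M$, however complicated $\phi$ is. A kernel of bounded rank can be bounded on the diagonal and huge away from it, as $\cosh k(\zeta-\bar\eta)$ shows. Lemma \ref{nodrift} uses pseudoconvexity to exclude exponential behavior of this kind. Lemma \ref{tube} shows that there is no other way for the bound to fail.

\begin{lemma}\label{psh}
There is $H_0>0$ such that, for $0<H\le H_0$, there is a plurisubharmonic function $\Psi$ on
\[
U_H=\{z:|z|<H^{1/d},\ |P(z)|<H^{1-\vartheta}\}
\]
with $|\Psi-P|\le H^{1+\vartheta}$.
\end{lemma}

\begin{proof}
Write $\mathcal L$ for the Levi form. Near $\partial\Omega$, pseudoconvexity gives
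\[
\mathcal L_r(X)\ge-C|r||X|^2-C|\partial r\,X||X|.
\]
The derivatives of $r-P$ of order at most two are $O(|z|^{d-1})$. Put $b=H^{1-1/d}$. On $U_H$ we have $|z|^{d-1}\le b$ and $|P|\le b/4$, so
\[
\mathcal L_P(X)\ge-Cb|X|^2-C|\partial P\,X||X|.
\]
Let $\Psi=P+P^2/b+C'b|z|^2$. If $C'$ is large, then
\[
\mathcal L_\Psi(X)=(1+2P/b)\mathcal L_P(X)+2|\partial P\,X|^2/b+C'b|X|^2\ge0.
\]
Finally, $|\Psi-P|\le H^{1+2\vartheta}+C'H^{1+4\vartheta}$ on $U_H$.
\end{proof}

\begin{lemma}\label{nodrift}
There are $\sigma,L_1>0$, depending only on $n$ and $d$, with the following property. Let $H\le H_0$ and $L_1\le L\le\vartheta\log(1/H)$. Suppose that
\[
\frac PH=\sum_{i,l\le s}A_{il}\,\overline{p_i}\,p_l+\sum_{s<l\le M}\pm|p_l|^2,
\]
where $1\le s\le M$, $p_l\in\mathcal P$, and $A$ is Hermitian. Then it is impossible that for every $\tau\in[1,e^L]$ there exist positive numbers $\tau_1=\tau,\tau_2,\dots,\tau_s$ and points $z_1,\dots,z_{s^2}\in\C^n$ for which the matrix $A^\tau=(\tau_i\tau_lA_{il})$ and the column vectors $Y_b=(p_i(z_b)/\tau_i)_{i\le s}$ satisfy
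\begin{enumerate}
\item[(a)] $\|A^\tau\|,\ \|(A^\tau)^{-1}\|,\ |Y_b|\le e^{\sigma L}$;
\item[(b)] $\|B\|\le e^{\sigma L}\max_b|Y_b^*BY_b|$ for every complex $s\times s$ matrix $B$;
\item[(c)] $|z_b|\le\frac12H^{1/d}$, and $|p_l(z_b)|\le e^{-L}$ for $l>s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that such data exist. The tuples $(\tau;\tau_i,z_b,Y_b,p_l(z_b))$ satisfying (a)--(c) form a semialgebraic set. Its complexity is bounded in terms of $n$ and $d$ only. Apply Lemma \ref{annulus}, and with its constants put $\sigma=c/(6q)$.

All entries of the tuple become periodic holomorphic functions of $\omega$ of the form \eqref{mono}, and the polynomial identities between them persist. By \eqref{mono}, the inequalities (c) hold on the whole strip up to a factor $3/2$, provided that $L_1$ is large. Let $\nu_i$ be the exponent of $\tau_i$, so that $\nu_1=1$. Let $A^0$ and $Y_b^0$ be the values of $A^\tau$ and $Y_b$ at $\omega=0$.

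The $(i,l)$ entry of $A^\tau$ has exponent $\nu_i+\nu_l$. If an entry of $A^\tau$ or $Y_b$ has nonzero exponent, then (a) at $\omega=\pm cL$ shows that its value at $0$ is
\begin{equation}\label{tiny}
O(e^{\sigma L-cL/q})=O(e^{-5\sigma L}).
\end{equation}
Let $A_\nu$ be obtained from $A^0$ by keeping the entries with $\nu_l=\nu=-\nu_i$ and replacing the others by zero. For $\omega=x+iy$ with $|x|\le1$, we get from (a), (c), \eqref{mono} and \eqref{tiny} that
\begin{equation}\label{trig}
\frac{P(z_b(\omega))}H=\sum_\nu\bigl((Y_b^0)^*A_\nu Y_b^0\bigr)e^{2i\nu y}+O(e^{-3\sigma L}).
\end{equation}
The sum is a real function $u(y)$ of size $O(e^{3\sigma L})$. Since $3\sigma<1$ and $e^L\le H^{-\vartheta}$, it follows that $z_b(\omega)\in U_H$. By Lemma \ref{psh}, $u$ differs by $O(e^{-3\sigma L})$ from a subharmonic function on the cylinder $(-1,1)\times\R/2\pi q\mathbb Z$.

Fix a nonzero test function $\chi\ge0$ on $(-1,1)$. Test the subharmonicity against $\chi(x)(1+\cos(2y+y_0))$. As $u$ does not depend on $x$ and $\int\chi''=0$, we obtain
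\[
\int_0^{2\pi q}u(y)\cos(2y+y_0)\,dy\le Ce^{-3\sigma L}\qquad\text{for all }y_0\in\R.
\]
Hence $(Y_b^0)^*A_1Y_b^0=O(e^{-3\sigma L})$ for every $b$. By (b), $\|A_1\|=O(e^{-2\sigma L})$. Each entry in the first column of $A^0$ either belongs to $A_1$ or satisfies \eqref{tiny}. So this column is $O(e^{-2\sigma L})$. For large $L$ this contradicts $\|(A^0)^{-1}\|\le e^{\sigma L}$.
\end{proof}

In the next proof we use the space of positive definite Hermitian $s\times s$ matrices, with the distance
\[
\dist(\Gamma,\Gamma')=\|\log(\Gamma^{-1/2}\Gamma'\Gamma^{-1/2})\|_{HS},
\]
where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. It is a CAT(0) space on which $GL_s(\C)$ acts by isometries. In a suitable basis, any geodesic segment has the form $\diag(e^{2u\mu_1},\dots,e^{2u\mu_s})$, $0\le u\le1$. See \cite[II.10]{BH}.

\begin{lemma}\label{tube}
Let $P_j$ be the Taylor polynomials at a sequence of boundary points. Let $H_j\to0$ and $R_j\to\infty$, and let $\phi_j:D_{R_j}\to\C^n$ be holomorphic with $\sup|\phi_j|=o(H_j^{1/d})$. Suppose that the kernels
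\[
V_j(\zeta,\eta)=P_j(\phi_j(\zeta),\phi_j(\eta))/H_j
\]
are uniformly bounded on $\{(\zeta,\eta)\in D_{R_j}^2:|\zeta-\eta|\le10\}$. Then a subsequence is uniformly bounded on each compact subset of $\C^2$.
\end{lemma}

\begin{proof}
We omit the index $j$. We may assume that no nonzero $p\in\mathcal P$ vanishes on the image of $\phi$. Indeed, add to $\phi$ a tiny generic multiple of $(\zeta,\zeta^{d+1},\dots,\zeta^{(d+1)^{n-1}})$. The Wronskian of the monomials along the new curve is a nonzero polynomial in the multiplier.

For integers $R\ge1$ and $s\ge1$ put
\begin{gather*}
G(R)=\log\Bigl(3+\sup_{D_R\times D_R}|V|\Bigr),\qquad
W_s(R)=\max_{\zeta_i,\eta_l\in\overline{D_R}}\bigl|\det(V(\zeta_i,\eta_l))_{i,l\le s}\bigr|,\\
k_s=1+\log^+\frac1{W_s(1)},\qquad k_0=1.
\end{gather*}
Since $V$ has rank at most $M$, we have $k_s=\infty$ for $s>M$. Pass to a subsequence along which all $G(R)$ and all $k_s/G(R)$ have limits in $[0,\infty]$. Suppose, for a contradiction, that some $G(R)$ tends to infinity.

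Let $s$ be the largest index such that $k_s/G(R_0)$ is bounded for some $R_0$, and put $k=k_s$. After increasing $R_0$,
\begin{equation}\label{scales}
G(R_0)\to\infty,\qquad k\le CG(R_0),\qquad G(R)=o(k_{s+1})\ \text{ for every }R.
\end{equation}
Let $T$ be a large integer. Below, $C$ and $c$ are independent of $j$ and of $T$, and all assertions hold for $j\ge j(T)$.

\medskip
\emph{Step 1: reduction to rank $s$.} Put $R=5T^2$. Diagonalize $P/H$ with respect to the Hermitian norm $\|p\circ\phi\|_{L^2(D_{2R})}$ on $\mathcal P$. This gives $P/H=\sum_{l\le M}\pm|p_l|^2$, where the functions $f_l=p_l\circ\phi$ are orthogonal and their squared norms satisfy $\lambda_1\ge\dots\ge\lambda_M$.

By the Cauchy--Binet formula, the $L^2$ norm on $D_{2R}^{2i}$ of the $i\times i$ minor of $V$ is comparable to $\lambda_1\cdots\lambda_i$. If $s<M$, this and the sub-mean value inequality give
\[
\lambda_{s+1}\le C_T\,e^{k}\,W_{s+1}(2R).
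\]
The function $\log W_{s+1}$ is convex in the logarithm of the radius. It equals $1-k_{s+1}$ at radius $1$ and is at most $CG(4R)$ at radius $4R$. By \eqref{scales}, $\lambda_{s+1}\le e^{-c_Tk_{s+1}}$. Consequently, for every fixed $B$ and large $j$,
\begin{equation}\label{tail}
|f_l|\le e^{-BG(R_0)}\quad\text{on }D_R,\qquad l>s.
\end{equation}
In particular $s\ge1$. Put $F=(f_1,\dots,f_s)^{\mathsf T}$, let $A$ be the diagonal matrix of the first $s$ signs, and set
\[
V'(\zeta,\eta)=F(\eta)^*AF(\zeta).
\]
By \eqref{scales} and \eqref{tail}, $V-V'=o(e^{-k})$ on $D_R^2$. So $|V'|\le C$ there when $|\zeta-\eta|\le10$, and there are $a_i,b_l\in\overline\D$ with $|\det(V'(a_i,b_l))_{i,l\le s}|\ge e^{-k}$.

\medskip
\emph{Step 2: the Gram matrices move at speed $O(k)$.} Let
\[
\Delta(\zeta)=\det\bigl(F(\zeta+a_1),\dots,F(\zeta+a_s)\bigr).
\]
Then $|\Delta(\zeta)|^2=|\det(V'(\zeta+a_i,\zeta+a_l))|\le C$ on $D_{R-1}$. In the same way $|\det(F(b_1),\dots,F(b_s))|\le C$. Hence $|\Delta(0)|\ge ce^{-k}$. For $|\zeta|\le2T$, the three circles theorem with center $\zeta$ and radii $1$, $2T$, $4T^2$ gives
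\[
\sup_{D(\zeta,1)}|\Delta|\ge ce^{-2k}.
\]
Define $\Gamma(\zeta)=\int_{D(\zeta,3)}FF^*$. By the sub-mean value inequality,
\begin{equation}\label{submean}
F(\zeta')F(\zeta')^*\le\Gamma(\zeta)\qquad\text{for }|\zeta'-\zeta|\le2.
\end{equation}
Hadamard's inequality now yields $\det\Gamma(\zeta)\ge e^{-Ck}$ for $|\zeta|\le2T$.

The Hilbert--Schmidt norm of $S(\zeta,\eta)=\Gamma(\zeta)^{1/2}A\Gamma(\eta)^{1/2}$ is the $L^2$ norm of $V'$ on $D(\zeta,3)\times D(\eta,3)$. Also $|\det S(\zeta,\zeta)|=\det\Gamma(\zeta)$. Thus
\begin{equation}\label{S}
\|S(\zeta,\eta)\|\le C\ \text{ for }|\zeta-\eta|\le1,\qquad \|S(\zeta,\zeta)^{-1}\|\le e^{Ck}.
\end{equation}
We have $S(\zeta,\eta)=S(\zeta,\zeta)\Gamma(\zeta)^{-1/2}\Gamma(\eta)^{1/2}$, and $|V'(\zeta,\eta)|\le\|S(\zeta,\eta)\|$ by \eqref{submean}. It follows that, for $\zeta,\eta\in D_{2T}$,
\begin{equation}\label{lip}
\log|V'(\zeta,\eta)|-C\le\dist(\Gamma(\zeta),\Gamma(\eta))\le Ck(1+|\zeta-\eta|).
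\end{equation}
In particular $G(R_0)\le Ck$. So $k\asymp G(R_0)\to\infty$.

\medskip
\emph{Step 3: they make linear progress.} Choose points $a+b$ and $a-b$ in $\overline{D_{R_0}}$ with $\log|V(a+b,a-b)|\ge ck$. The function
\[
\psi(\omega)=V(a+b\omega,\,a-b\bar\omega)
\]
is holomorphic. It is bounded by $C$ on the imaginary axis, where the two arguments agree. In the right half-disc of radius $T/(2R_0)$, the semicircle has harmonic measure at most $C/T$ at $\omega=1$. The two constants theorem gives
\begin{equation}\label{growth}
G(T)\ge ckT.
\end{equation}
By \eqref{lip} there are $\zeta_0,\zeta_1\in D_T$ with $\dist(\Gamma(\zeta_0),\Gamma(\zeta_1))\ge ckT$. Since $G(T)\le\log(C/H)$ and \eqref{growth} holds for each large $T$, we also get
\begin{equation}\label{ksmall}
k=o(\log(1/H)).
\end{equation}

\medskip
\emph{Step 4: part of the path is almost geodesic.} This step is a coarse differentiation argument, as in \cite{EFW}. Let $g(u)=\Gamma(\zeta_0+u(\zeta_1-\zeta_0))$ for $0\le u\le1$, and let $Q$ be a large integer. Put
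\[
v_l=Q^l\max_{0\le i<Q^l}\dist\bigl(g(iQ^{-l}),g((i+1)Q^{-l})\bigr).
\]
The $v_l$ are nondecreasing, and they lie in $[ckT,CkT]$ as long as $Q^l\le\sqrt T$. If $T$ is large in terms of $Q$, there is therefore an $l$ with $Q^{l+1}\le\sqrt T$ and $v_{l+1}\le(1+Q^{-2})v_l$.

Take an interval realizing $v_l$. Let $\gamma:[0,1]\to\{\Gamma>0\}$ be the geodesic joining the images of its endpoints. Its length $\Lambda=v_lQ^{-l}$ satisfies
\begin{equation}\label{Lambda}
ck\sqrt T\le\Lambda\le CkT.
\end{equation}
Divide the interval into $Q$ equal parts. With $u=i/Q$, the image of the $i$th division point is within $(1+Q^{-2})u\Lambda$ of $\gamma(0)$ and within $(1+Q^{-2})(1-u)\Lambda$ of $\gamma(1)$. By the CAT(0) inequality, its squared distance from $\gamma(u)$ is at most
\[
u(1-u)\bigl((1+Q^{-2})^2-1\bigr)\Lambda^2\le\Lambda^2/Q^2.
\]
So every point of $\gamma$ is within $2\Lambda/Q$ of some $\Gamma(\zeta)$ with $\zeta\in D_T$.

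Reverse $\gamma$ if necessary, and make a linear change of $p_1,\dots,p_s$, changing $F$ and $A$ accordingly. This does not affect \eqref{submean}--\eqref{lip}. We may then assume that
\[
\gamma(u)=\diag(e^{2u\mu_1},\dots,e^{2u\mu_s}),\qquad L:=\mu_1=\max_i|\mu_i|\asymp\Lambda.
\]

\medskip
\emph{Step 5: the contradiction.} We produce the data excluded by Lemma \ref{nodrift}. Given $u\in[0,1]$, put $\tau_i=e^{u\mu_i}$, choose $\zeta\in D_T$ with $\dist(\Gamma(\zeta),\gamma(u))\le2\Lambda/Q$, and set $Y=(f_i/\tau_i)_{i\le s}$. Let $E=k+L/Q$.

By \eqref{lip}, for $|\zeta'-\zeta|\le6$ the matrix $\int_{D(\zeta',3)}YY^*$ lies between $e^{-CE}I$ and $e^{CE}I$. Hence \eqref{submean} and \eqref{S} give
\[
|Y|\le e^{CE}\ \text{ on }D(\zeta,6),\qquad \|A^\tau\|,\ \|(A^\tau)^{-1}\|\le e^{CE}.
\]
Let $\|B\|=1$. The kernel $Y(\eta')^*BY(\zeta')$ is holomorphic in $(\zeta',\overline{\eta'})$. It is at most $e^{CE}$ on $D(\zeta,6)^2$, and its $L^2$ norm on $D(\zeta,3)^2$ is at least $e^{-CE}$. In these coordinates the diagonal is a totally real plane, so its open pieces are not pluripolar. The two constants theorem gives
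\[
\max_{\overline{D(\zeta,3)}}|Y^*BY|\ge e^{-CE}.
\]
In particular the $s^2$ functions $\overline{Y_i}Y_l$ are linearly independent. Choose $s^2$ points $\eta_b\in\overline{D(\zeta,3)}$ maximizing the modulus of their evaluation determinant. By Cramer's rule, the last maximum is at most $s^2$ times the maximum over the $\eta_b$.

With $z_b=\phi(\eta_b)$, conditions (a) and (b) of Lemma \ref{nodrift} thus hold with $e^{CE}$ in place of $e^{\sigma L}$. By \eqref{Lambda}, $E\le C(T^{-1/2}+Q^{-1})L$. Fix first $Q$ and then $T$ so large that $CE\le\sigma L$. Since $L\le CTG(R_0)$, condition (c) follows for large $j$ from \eqref{tail} and the hypothesis on $\sup|\phi|$. Finally, $L\to\infty$, and $L=o(\log(1/H))$ by \eqref{ksmall}. As $u$ runs over $[0,1]$, the number $\tau_1$ runs over $[1,e^L]$. This contradicts Lemma \ref{nodrift}.
\end{proof}

We now combine Lemma \ref{tube} with a rescaling in the style of Brody \cite{Br}.

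\begin{proof}[Proof of Theorem \ref{polar}]
Put $w=h+\delta\circ\phi$. For small $h$, Taylor's theorem gives
\begin{equation}\label{taylor}
|P\circ\phi+\delta\circ\phi|\le h^2.
\end{equation}
Let $\tau(\zeta)$ be the largest $\tau\le1-|\zeta|$ such that
\[
|P(\phi(\cdot),\phi(\cdot))|\le4w(\zeta)\quad\text{on }D(\zeta,\tau)^2.
\]
This function is locally bounded below by positive constants. Since $w(0)\le2h$, it suffices to bound $\tau(0)$ from below.

Suppose that $h\to0$ and $\tau(0)\to0$ along a sequence of discs, and put $R=\tau(0)^{-1/2}$. Start at $\zeta=0$. Whenever $D(\zeta,R\tau(\zeta))$ contains a point where $\tau<\tau(\zeta)/2$, move to that point. The total displacement is at most $2R\tau(0)\to0$, so the process stops. We obtain points $\zeta_*\to0$ with $\tau_*:=\tau(\zeta_*)\le\tau(0)$ and $\tau\ge\tau_*/2$ on $D(\zeta_*,R\tau_*)$.

Let $H=w(\zeta_*)$. Then $h\le H\to0$ and $|\phi|\le H^{2/d}$. Reparametrize $\phi$ and $w$ by $\zeta\mapsto\zeta_*+\tau_*\zeta/30$, and put $V(\zeta,\eta)=P(\phi(\zeta),\phi(\eta))/H$. For $|\zeta|<30R$ we now have
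\[
|V|\le4w(\zeta)/H\quad\text{on }D(\zeta,15)^2.
\]
By \eqref{taylor}, this implies $w\le6w(\zeta)$ on $D(\zeta,15)$. As $w(0)=H$, the kernels $V$ are locally uniformly bounded on the tube $\{|\zeta-\eta|<15\}$. A subsequence converges there.

On the diagonal the limit is nonpositive by \eqref{taylor}, and subharmonic by Lemma \ref{psh}. By Liouville's theorem it is a constant $v$, and $v\in[-1,0]$ by \eqref{taylor} at the origin. Hence the limit equals $v$ on the whole tube. After restricting $\phi$ to discs whose radii tend to infinity slowly enough, we have $|V|\le2$ for $|\zeta-\eta|\le10$.

By Lemma \ref{tube} and Vitali's theorem, a subsequence converges to $v$ locally uniformly on $\C^2$. So eventually $|V|\le4$ on $D_{60}^2$. In the original parameter this says that $\tau(\zeta_*)\ge2\tau_*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{est}]
Take $\beta$ from Lemma \ref{small} and fix $d>2/\beta$. Let $\phi:\D\to\Omega$ be holomorphic, and put $z=\phi(0)$ and $h=\delta(z)$. If $h$ is small, Theorem \ref{polar} applies to $\phi(\zeta/2)$ with $\xi=\pi(z)$. Cauchy's estimate for $\zeta\mapsto P(\phi(\zeta),z)$ gives $|\partial P(z)\phi'(0)|\lesssim h$. Since $|\partial(r-P)(z)|\lesssim h^d$ and $|\phi'(0)|\lesssim1$, we get
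\[
|\partial r(z)\phi'(0)|\lesssim|r(z)|.
\]
This is trivial when $h$ is not small. Therefore $\alpha\tK\le K$ for some $\alpha\in(0,1]$. The function $\log|r|$ is $1$-Lipschitz for $d_{\tK}$, and $|r|\asymp\delta$ on $\Omega$. This proves \eqref{log}.

The upper bound in \eqref{gm} is Lemma \ref{path}. The lower bound is an instance of \cite[Theorem 1.3]{LPW}, and we include a short proof. Take a curve from $x$ to $y$ of $\tK$-length $\ell$. At arc length $s$ we have $\delta\lesssim\delta(x)e^s\wedge\delta(y)e^{\ell-s}$. By \eqref{power},
\[
|x-y|\lesssim\int_{\R}\bigl(\delta(x)e^s\wedge\delta(y)e^{\ell-s}\bigr)^{1/m}ds
=2m\bigl(e^{\ell/2}\sqrt{\delta(x)\delta(y)}\bigr)^{1/m}.
\]
Also $\delta(x)\vee\delta(y)\lesssim e^{\ell/2}\sqrt{\delta(x)\delta(y)}$. Hence $\ell\ge g_m(x,y)-C$.

By \eqref{gm}, $d_{\tK}(o,x)=\log(1/\delta(x))+O(1)$, and
\[
|x-y|^m+\delta(x)\vee\delta(y)\lesssim\exp\bigl(-(x|y)_o^{\tK}\bigr)\lesssim t(x,y).
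\]
So the Gromov sequences for $d_{\tK}$ are the sequences converging to boundary points, and two of them are related exactly when their limits agree. Passing to the limit gives \eqref{tprod}.

Finally, suppose that the left inequality in \eqref{tprod} holds with some exponent $\mu\ge1$. Let $\phi:\D\to\Omega$ be holomorphic with $x=\phi(0)$ near $\partial\Omega$, and let $y\in\phi(D_{1/2})$. Then $d_{\tK}(x,y)\le C$, and so $\delta(y)\asymp\delta(x)$. For $x'$ close enough to $\pi(x)$ and $y'$ close enough to $\pi(y)$, the triangle inequality through $x,y$ and \eqref{gm} give
\[
d_{\tK}(x',y')\le\log\frac{\delta(x)}{\delta(x')}+\log\frac{\delta(x)}{\delta(y')}+C.
\]
Thus $(\pi(x)|\pi(y))_o^{\tK}\ge\log(1/\delta(x))-C$, and $|x-y|\lesssim\delta(x)^{1/\mu}$. Cauchy's estimate gives $|\phi'(0)|\lesssim\delta(x)^{1/\mu}$, which is \eqref{power} with $m=\mu$.
\end{proof}

\section{Boundary extensions of mappings}

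Let $\Omega$ be smoothly bounded, pseudoconvex and of finite type. We record two consequences of Theorem \ref{est}:
\begin{gather}
\alpha\log\frac1{\delta(x)}-C\le d_K(o,x)\le\log\frac1{\delta(x)}+C,\label{radial}\\
d_K(x,y)\le B\ \Longrightarrow\ |x-y|\le C_B\,\delta(x)^{1/m}.\label{ball}
\end{gather}
For the second, note that $g_m(x,y)$ is bounded when $d_K(x,y)\le B$. This gives $\delta(y)\asymp\delta(x)$ and then $|x-y|^m\lesssim\delta(x)$. By \eqref{radial}, the length space $(\Omega,d_K)$ is proper, and hence geodesic.

\begin{proof}[Proof of Theorem \ref{product}]
(a) We use a quantitative form of the visibility argument of Bharali and Zimmer \cite{BZ}. Let $\gamma$ be a unit speed geodesic from $x$ to $y$, parametrized so that $\gamma(0)$ is closest to $o$. Put $\ell=d_K(o,\gamma(0))$. The triangle inequality gives $\ell\ge(x|y)_o$ and
\[
d_K(o,\gamma(s))\ge\ell\vee(|s|-\ell)\ge(\ell+|s|)/3.
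\]
By \eqref{radial}, $\delta(\gamma(s))\lesssim e^{-(\ell+|s|)/3}$. Summing \eqref{ball} over unit intervals gives $|x-y|\lesssim e^{-\ell/(3m)}$. Therefore
\begin{equation}\label{A}
t(x,y)\lesssim e^{-(x|y)_o/(3m)}.
\end{equation}

(b) Gromov products are nonnegative, so we may assume that $t=t(x,y)$ is small. On geodesics from $o$ to $x$ and from $o$ to $y$, choose points $x'$ and $y'$ with $\delta(x')=\delta(y')=t$. Then
\[
(x|x')_o=d_K(o,x')\ge\alpha\log(1/t)-C,
\]
and the same holds for $y,y'$. By \eqref{A}, $|x-x'|+|y-y'|\lesssim t^{\alpha/(3m)}$. Hence $t(x',y')\lesssim t^{\alpha/(3m)}$.

Put $\kappa=\alpha^2/(6m)$. By Lemma \ref{path} and \eqref{radial}, the standard path from $x'$ to $y'$ has Kobayashi length at most $2\log(1/t)+C$, and its points $z$ satisfy
\[
d_K(o,z)\ge2\kappa\log(1/t)-C.
\]
Cut it into $\lceil2/\kappa\rceil$ pieces of equal length. Consecutive division points $z,z'$ satisfy
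\[
(z|z')_o\ge d_K(o,z)-d_K(z,z')\ge\kappa\log(1/t)-C.
\]
Together with $x$ and $y$ they form the required chain, with $N=\lceil2/\kappa\rceil+2$. By \eqref{A}, part (a) holds with the same $\kappa$.

If $(\Omega,d_K)$ is Gromov hyperbolic, then $(x|y)_o\ge\min_i(x_{i-1}|x_i)_o-CN$. Thus
\[
t(x,y)^{1/\kappa}\lesssim e^{-(x|y)_o}\lesssim t(x,y)^\kappa.
\]
This identifies $\partial_G\Omega$ with $\partial\Omega$. In the limit it gives $|a-b|^{1/\kappa}\lesssim e^{-(a|b)_o}\lesssim|a-b|^\kappa$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i)$\Rightarrow$(ii). By Theorem \ref{product}(a), every Gromov sequence converges to a point of $\partial\Omega$, and related sequences have the same limit. This defines a map $\partial_G\Omega\to\partial\Omega$. It is onto by \eqref{radial} and Lemma \ref{subseq}.

To see that it is injective, let $(x_j)$ and $(y_j)$ be Gromov sequences with the same limit. Theorem \ref{product}(b) gives sequences $(z^i_j)_j$, $0\le i\le N$, with $z_j^0=x_j$, $z_j^N=y_j$ and $(z^{i-1}_j|z^i_j)_o\to\infty$. In particular $d_K(o,z_j^i)\to\infty$. By Lemma \ref{subseq}, along a common subsequence all of them are Gromov sequences, and consecutive ones are related. A Gromov sequence is related to each of its subsequences. Hence $(x_j)$ and $(y_j)$ are equivalent.

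Let $0<\varepsilon\le\kappa$. We have $|x-y|\lesssim d_K(x,y)\wedge e^{-\varepsilon(x|y)_o}$ by Theorem \ref{product}(a). Summing over chains gives $|x-y|\lesssim\rho_\varepsilon(x,y)$. On the other hand, $\rho_\varepsilon\le d_K$, and $\rho_\varepsilon(x,y)\lesssim t(x,y)^{\kappa\varepsilon}$ by Theorem \ref{product}(b). In view of \eqref{alt},
\[
|x-y|\lesssim\rho_\varepsilon(x,y)\lesssim|x-y|^{\kappa\varepsilon/2},\qquad x,y\in\Omega.
\]
Taking limits along Gromov sequences extends these inequalities to the closures.

\medskip
(ii)$\Rightarrow$(i). Let the extension be $\theta$-bi-H\"older. Since $\varepsilon\le1$,
\[
|e^{-\varepsilon d_K(o,x)}-e^{-\varepsilon d_K(o,y)}|\le d_K(x,y)\wedge e^{-\varepsilon(x|y)_o}.
\]
So $e^{-\varepsilon d_K(o,\cdot)}$ is $1$-Lipschitz for $\rho_\varepsilon$. It tends to zero along Gromov sequences. The extension maps a nearest boundary point $\xi$ of $x$ into $\partial_G\Omega$, and therefore
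\begin{equation}\label{conv}
e^{-\varepsilon d_K(o,x)}\le\rho_\varepsilon(x,id(\xi))\lesssim\delta(x)^\theta.
\end{equation}
Thus $\Omega$ is Kobayashi complete. It is therefore taut, and hence pseudoconvex; see \cite{JP}.

If $d_K(x,y)\le1$, then $(x|y)_o\ge d_K(o,x)-1$, so \eqref{conv} gives
\begin{equation}\label{conv2}
|x-y|\lesssim\rho_\varepsilon(x,y)^\theta\lesssim\delta(x)^{\theta^2}.
\end{equation}
Let $\psi$ be a holomorphic germ at $\xi\in\partial\Omega$ with $\operatorname{ord}(\psi-\xi)=p$ and $r\circ\psi=O(|\zeta|^q)$. For a large constant $B$ and all small $s>0$, the map
\[
\phi_s(\zeta)=\psi(s\zeta)-Bs^q\,\vec n(\xi)
\]
sends $\D$ into $\Omega$. Applying \eqref{conv2} to $\phi_s(0)$ and $\phi_s(1/2)$ gives $s^p\lesssim s^{q\theta^2}$. Hence $q/p\le\theta^{-2}$, and every boundary point has type at most $\theta^{-2}$.
\end{proof}

The last proof is a discrete form of the Hardy--Littlewood argument. For Lipschitz maps, the passage from logarithmic growth of $d_K$ to H\"older extension is carried out in \cite{S2}.

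\begin{proof}[Proof of Theorem \ref{qi}]
Let $\alpha_i,m_i,\delta_i,t_i$ refer to $\Omega_i$. By \eqref{radial} in both domains and the lower quasi-isometry bound,
\[
\delta_2(f(z))\lesssim\delta_1(z)^{\alpha_1/\lambda}.
\]
Put $\theta=\alpha_1/(\lambda m_2)$. If $z,z'\in\Omega_1$ are at bounded Kobayashi distance, then so are their images, and \eqref{ball} gives $|f(z)-f(z')|\lesssim\delta_1(z)^\theta$.

Let $t=t_1(x,y)$ be small. On the standard path from $x$ to $y$, mark $x$, $y$ and the points of the two normal segments at depths $12te^{-i}$, $i\ge0$. Consecutive marked points are at bounded Kobayashi distance. Summing a geometric series, we obtain
\begin{equation}\label{holder}
t_2(f(x),f(y))\lesssim t_1(x,y)^\theta.
\end{equation}
This is trivial when $t$ is not small. By \eqref{holder}, $f$ has a limit in $\partial\Omega_2$ at every point of $\partial\Omega_1$. The resulting extension $\bar f$ is continuous at boundary points and $\theta$-H\"older on $\partial\Omega_1$.

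The same argument applies to a coarse inverse $g$ of $f$, which is a $(\lambda,k')$-quasi-isometry for some $k'$. The maps $g\circ f$ and $f\circ g$ move points a bounded Kobayashi distance. By \eqref{ball}, the boundary maps of $f$ and $g$ are inverse to each other. This proves the first assertion with $\kappa=(\alpha_1/m_2)\wedge(\alpha_2/m_1)$.

If $k=0$, then also $|f(x)-f(y)|\lesssim d_K(x,y)$. Together with \eqref{alt} and \eqref{holder}, this shows that $f$ is $(\theta/2)$-H\"older on $\Omega_1$. If $f$ is onto, the same reasoning applies to $f^{-1}$.
\end{proof}

\end{document}
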